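\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[Circle actions and large index]{Circle actions on symplectic manifolds of large index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a $2n$-dimensional compact monotone symplectic manifold of index $k>(n+1)/2$, with $b_{2i}(M)=1$ for $i\le n+1-k$. We prove that if $M$ carries a non-trivial Hamiltonian circle action, then $k=n$ or $k=n+1$. Nothing is assumed on the fixed point set, and both numerical hypotheses are sharp. As a consequence, a Hamiltonian circle action with $n+1$ fixed points has the weights, cohomology ring and Chern classes of a linear action on $\CP^n$ or on a quadric, unless the index is at most $(n+1)/2$ and the degree is exponentially large in $n$. We also deduce Hartshorne's conjecture on complete intersections for $\C^*$-invariant submanifolds whose dimension is at least three times their codimension.
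\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Consider a non-trivial Hamiltonian circle action on a compact connected symplectic manifold $(M,\omega)$ of dimension $2n$. The tangent space at a fixed point is a sum of complex lines, on each of which $g\in S^1$ acts by some power $g^w$. The non-zero integers $w$ that occur are the \textbf{weights} of the point. Suppose that $x=[\omega]$ is a primitive integral class and that $c_1(M)=kx$ in $H^2(M;\mathbb{R})$ for a positive integer $k$. We then say that $M$ has \textbf{index} $k$ and \textbf{degree} $\int_M x^n$. The projective space $\CP^n$ has index $n+1$, and for $n\ge 2$ the quadric $Q_n\subset\CP^{n+1}$ has index $n$.

The action has at least $n+1$ fixed points. If it has exactly $n+1$, then $M$ has the Betti numbers of $\CP^n$, and the index is defined after rescaling $\omega$. Motivated by Petrie's conjecture on circle actions on homotopy projective spaces \cite{P}, Tolman asked which cohomology rings, Chern classes and weights can occur in this situation \cite{T}.

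In dimension 6 this is the case of 4 fixed points. For actions that only preserve an orientation, Jang found two types of weights and signs \cite{J}. For Hamiltonian actions, Tolman found four possibilities \cite{T}. They are realized by $\CP^3$, $Q_3$, and the Fano threefolds $V_5$ and $V_{22}$ \cite{M}. In dimension 8 only the data of $\CP^4$ occurs, by the work of Godinho and Sabatini \cite{GS} and of Jang and Tolman \cite{JT}. In dimension 10 a coadjoint orbit of $G_2$ appears; it is studied in \cite{Li2}.

In arbitrary dimension, Hattori \cite{Hat} and Li \cite{Li1} determined the data under the assumption that the index is $n+1$ or $n$, and Li and Tolman treated the related case of two fixed components \cite{LT}. The general restrictions on the index that we know of are that $1\le k\le n+1$ and that $k$ divides $n(n+1)^2/2$; see \cite{GS}.

Our main result is that no other index above $(n+1)/2$ occurs. This holds for an arbitrary fixed point set, and only the Betti numbers of low degree matter.

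\begin{theorem}\label{t11}
Let $M$ be a $2n$-dimensional compact connected symplectic manifold of index $k$ with a non-trivial Hamiltonian circle action. Suppose that
\[
k>\frac{n+1}{2}\qquad\text{and}\qquad b_{2i}(M)=1\ \text{ for }\ 0\le i\le n+1-k .
\]
Then $k=n$ or $k=n+1$.
\end{theorem}

The first inequality cannot be made weak, and the range of $i$ cannot be shortened; see Examples \ref{e25} and \ref{e26}. The theorem shows, for instance, that a cubic hypersurface or an intersection of two quadrics of complex dimension at least 5 has no non-trivial circle action preserving its standard symplectic form.

Combining Theorem \ref{t11} with an inequality between the index and the degree, we obtain the following answer to Tolman's question for large index and for small degree.

\begin{theorem}\label{t12}
Let $M$ be a $2n$-dimensional compact connected symplectic manifold with a Hamiltonian circle action that has exactly $n+1$ fixed points. Scale $\omega$ so that $x=[\omega]$ generates $H^2(M;\Z)$, and let $k$ be the index. Then one of the following holds.
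\begin{enumerate}
\item $k=n+1$. The weights, the integral cohomology ring and the total Chern class are those of a linear action on $\CP^n$.
\item $k=n$, and $n\ge3$ is odd. The weights, the integral cohomology ring and the total Chern class are those of a linear action on $Q_n$.
\item $k\le (n+1)/2$ and $\int_M x^n>(1.03)^{n+1}$.
\end{enumerate}
\end{theorem}

Thus a given degree $d\ge 3$ occurs in only finitely many dimensions. Li conjectured that, for actions with isolated fixed points, the cohomology ring of $\CP^n$ forces the Chern classes of $\CP^n$, and raised the same question for the ring of $Q_n$ \cite{Li1}. These are the cases of degree 1 and 2. Theorem \ref{t12} covers the first for all $n$ and the second for $n\ge 23$. We do not classify Case (3), which contains $V_5$, $V_{22}$ and the orbit of $G_2$.

Theorem \ref{t11} also has content for projective manifolds. Hartshorne conjectured that a submanifold of $\CP^{n+e}$ of complex dimension $n>2e$ is a complete intersection \cite{Har}. We prove this in the presence of a circle symmetry, in the range $n\ge 3e$.

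\begin{theorem}\label{t13}
Let $X\subset\CP^{n+e}$ be a connected smooth projective variety of dimension $n\ge 3e$. Suppose that a linear action of $\C^*$ preserves $X$ and is non-trivial on $X$. Then $X$ is a linear subspace, or a quadric hypersurface in a linear subspace.
\end{theorem}

The proof of Theorem \ref{t11} does not examine the weights case by case. It uses the shift operators on equivariant quantum cohomology. These originate in the work of Seidel \cite{S} and of Okounkov and Pandharipande \cite{OP}, and were constructed for monotone symplectic manifolds in \cite{LJ} and \cite{GMP}. Under our hypotheses the quantum connection reduces to a hypergeometric equation. The shift operator is then an explicit ratio of products of linear forms. Since it must also be a polynomial in the equivariant parameters, the denominator has to cancel, and this is impossible when $k<n$.

Several ingredients have precedents. That only lines contribute to the quantum product by a divisor at large index was used by Beauville for complete intersections \cite{B}, whose hypergeometric equations were found by Givental \cite{G}. Passing from the quantum connection and the shift operators to difference equations follows ideas of Iritani \cite{I1,I2}. Section \ref{s4} is in the spirit of the Ore--Sato theorem on hypergeometric terms, and Lemma \ref{l53} resembles Landau's criterion for integral ratios of factorials.

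Section \ref{s2} collects the results that we quote. Section \ref{s3} turns the quantum connection into a difference equation of order one, and Section \ref{s4} determines the possible shapes of this equation. Theorem \ref{t11} is proved in Section \ref{s5} and Theorem \ref{t12} in Section \ref{s6}. Section \ref{s7} compares the results with the projective and the oriented categories and proves Theorem \ref{t13}.

\section{Background and preliminaries}\label{s2}

Let $M$ be a $2n$-dimensional compact connected symplectic manifold of index $k$ with a non-trivial Hamiltonian circle action. Choose the generator $\lambda$ of $H^2(BS^1;\Z)$ so that a line of weight $w$ has equivariant Chern class $-w\lambda$. Let
\[
\cE=H^{\mathrm{even}}_{S^1}(M;\C),\qquad \xi=\tfrac1k\,c_1^{S^1}(M)\in\cE .
\]
Degrees of cohomology classes are halved throughout, so that $\lambda$ and $\xi$ have degree 1. The restriction of $\xi$ to a fixed component $F$ is
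\begin{equation}\label{e21}
\xi|_F=x+a_F\lambda,\qquad\text{where } -k\,a_F \text{ is the sum of the weights at } F .
\end{equation}
We call $a_F$ the \textbf{level} of $F$ and write $\cA\subset\frac1k\Z$ for the set of levels. The levels are the critical values of a suitably normalized moment map. The lowest level $a_-$ is negative and the highest level $a_+$ is positive.

\begin{theorem}\label{t21}\cite{A,AB,K}
\begin{enumerate}
\item The $\C[\lambda]$-module $\cE$ is free, $\cE/\lambda\cE=H^{\mathrm{even}}(M;\C)$, and the pairing $\int_M\alpha\beta$ on $\cE$ is perfect.
\item The restriction from $\cE$ to the fixed point set is injective, and
\[
\int_M\alpha=\sum_F\int_F\frac{\alpha|_F}{e_{S^1}(\nu_F)},
\]
where $\nu_F$ is the normal bundle of $F$.
\item Each of $a_-$ and $a_+$ is the level of exactly one fixed component.
\end{enumerate}
\end{theorem}

In particular $\Pi(\xi)=0$, where
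\[
\Pi(D)=\prod_{a\in\cA}(D-a\lambda)^{n+1}.
\]

Let $z$ and $q$ be variables of degree $1$ and $k$, and put $\cQ=\cE[z,q^{\pm1}]$. Equivariant quantum multiplication by $\xi$ has the form
\[
\xi*\alpha=\xi\alpha+\sum_{d\ge1}q^dA_d\,\alpha .
\]
Here $\int_M(A_d\alpha)\beta$ is the equivariant Gromov--Witten invariant $\langle\xi,\alpha,\beta\rangle$ of spheres of area $d$. We only use that $A_d$ is a $\C[\lambda]$-linear endomorphism of $\cE$ of degree $1-dk$ which is self-adjoint for the pairing. The \textbf{quantum connection} is the operator
\[
\nabla=zq\frac{\partial}{\partial q}+\xi*{}
\]
on $\cQ$. The next theorem is the only other input from the theory of pseudoholomorphic curves.

\begin{theorem}\label{t22}\emph{[\textbf{Shift operators}]} \cite[Theorems 1.1 and 1.2]{GMP}, \cite{LJ}
For each $p\in k\Z$ there is a degree-preserving $\C[z,q^{\pm1}]$-linear map $S_p:\cQ\to\cQ$ such that
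\[
S_0=\mathrm{id},\qquad S_pS_{p'}=S_{p+p'},\qquad S_p(\lambda v)=(\lambda+pz)S_pv,\qquad S_p\nabla=\nabla S_p .
\]
\end{theorem}

These are Properties (A)--(C) in the introduction of \cite{GMP}, for the cocharacter $g\mapsto g^p$. In that paper the Novikov variable is $q^{1/k}$ and the connection is $k\nabla$; signs are matched by replacing $z$ or $p$ by its negative. The exponents of $q^{1/k}$ in $S_p$ are the vertical Chern numbers of sections of the associated $M$-bundle over $S^2$. They are divisible by $k$ when $p$ is, so only integral powers of $q$ occur above.

For actions with $n+1$ fixed points we need two more results.

\begin{lemma}\label{l23}\cite{T}, \cite[Sections 1--3]{Li1}
Suppose that a Hamiltonian circle action on $M$ has exactly $n+1$ fixed points. Then $H^{2i}(M;\Z)=\Z$ for $0\le i\le n$, and the index is defined after scaling $\omega$. The fixed points $P_0,\dots,P_n$ have levels $a_0<\dots<a_n$ with integral differences, and the following hold.
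\begin{enumerate}
\item The point $P_i$ has exactly $i$ negative weights.
\item For $m\ge1$, the number of negative weights at $P_i$ divisible by $m$ is at most the number of $j<i$ such that $m$ divides $a_i-a_j$.
\item The product of the negative weights at $P_i$ divides $\prod_{j<i}(a_i-a_j)$.
\end{enumerate}
\end{lemma}

Here (2) is Tolman's bound on the Morse index \cite[Lemma 3.1]{T}, applied to the component of $M^{\Z_m}$ through $P_i$. Statement (3) holds because the integral class $\prod_{j<i}(\xi-a_j\lambda)$ vanishes at the fixed points below $P_i$, so its value at $P_i$ is an integral multiple of the Euler class of the negative normal space.

\begin{theorem}\label{t24}\cite{Hat}, \cite[Theorems 1--3]{Li1}
Suppose that the action has exactly $n+1$ fixed points. If $k=n+1$, then Case (1) of Theorem \ref{t12} holds. If $k=n$, then Case (2) of Theorem \ref{t12} holds.
\end{theorem}

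We end this section with the examples showing that Theorem \ref{t11} is sharp.

\begin{exa}\label{e25}
The threefold $V_5$ has $n=3$ and $k=2$. The adjoint variety of $G_2$ has $n=5$ and $k=3$. Both have Hamiltonian circle actions with $n+1$ fixed points, and both satisfy $k=(n+1)/2<n$.
\end{exa}

\begin{exa}\label{e26}
The Grassmannian $Gr(2,5)$ has $n=6$ and $k=5$. The spinor variety $SO(10)/U(5)$ has $n=10$ and $k=8$. For both, $b_{2i}=1$ when $i<n+1-k$, and $b_{2i}=2$ when $i=n+1-k$.
\end{exa}

\section{A difference equation of order one}\label{s3}

In Sections \ref{s3}--\ref{s5} we assume the hypotheses of Theorem \ref{t11} and put
\[
N=n+1-k .
\]
The inequality $2k>n+1$ says that $N<k$, or equivalently that $2N\le n$. Our goal is to show that $N$ is $0$ or $1$.

\begin{lemma}\label{l31}
There is a polynomial $G(u,v)=\sum G_{ij}(\lambda)u^iv^j$, symmetric in $u,v$ and homogeneous of degree $N$ in $u,v,\lambda$, such that
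\[
\xi*\alpha=\xi\alpha+qA\alpha,\qquad A\alpha=\sum_{i,j}G_{ij}\,\xi^i\int_M\xi^j\alpha .
\]
Moreover, $\nabla^i1=\xi^i$ for $0\le i\le N$.
\end{lemma}

\begin{proof}
The module $\cE$ is generated in degrees at most $n$, so the image of $A_d$ is generated in degrees at most $n+1-dk$. Hence $A_d=0$ for $d\ge2$, and the image of $A=A_1$ is generated in degrees at most $N$. If $N<0$ we take $G=0$.

By the hypothesis on the Betti numbers, every element of $\cE$ of degree at most $N$ is a polynomial in $\xi$ and $\lambda$. The classes $1,\xi,\dots,\xi^n$ are linearly independent over $\C[\lambda]$, because $x^n\neq0$. As the pairing is perfect, we can write $A\alpha=\sum_{i\le N}\xi^i\int_M\eta_i\alpha$ with $\eta_i\in\cE$ of degree $N-i$. Each $\eta_i$ is again a polynomial in $\xi$ and $\lambda$, and this defines $G$. It is symmetric since $A$ is self-adjoint.

Finally, $A\xi^i$ has negative degree for $i<k-1$. Thus $\nabla^i1=\xi^i$ for $i\le k-1$, and $N\le k-1$.
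\end{proof}

We will use the following remark twice. The class $x$ is nilpotent on a fixed component $F$. So if $\ell$ is a non-zero linear form in $\lambda$ and $z$, then $x+\ell$ is not a zero divisor in $H^*(F;\C)[\lambda,z]$.

\begin{lemma}\label{l32}
The polynomial $G$ is not zero. In particular, $N\ge0$.
\end{lemma}

\begin{proof}
Suppose that $A=0$. Let $v\in\cE$ be the equivariant class of a fixed point of level $a_-$. It is non-zero of degree $n$, and $\nabla v=a_-\lambda v$. Put $p=2k$ and $J=-pa_-$, so that $J\ge2$. By Theorem \ref{t22}, the element $v'=S_{-p}v$ is non-zero of degree $n$ and satisfies $\nabla v'=(a_-\lambda+Jz)v'$.

Let $q^j\beta$, with $\beta\in\cE[z]$, be a non-zero term of $v'$. Since $A=0$,
\[
\bigl(\xi-a_-\lambda+(j-J)z\bigr)\beta=0 .
\]
Restricting to a fixed component on which $\beta$ is non-zero, we get $j=J$. Then $\beta$ has degree $n-Jk<0$, a contradiction.
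\end{proof}

Let $\F=\C(D,\lambda,z)$. For $f\in\F$ we display only the variable $D$, and we write $f^{(p)}$ for the result of substituting $\lambda+pz$ for $\lambda$. Since $\Pi(\xi)=0$, the element $D-\xi$ is invertible in $\cE\otimes_{\C[\lambda]}\F$, and its inverse has denominator $\Pi(D)$. For $\alpha\in\cE[z]$ define
\[
I(D)=\int_M\frac1{D-\xi},\qquad g(D)=G(D,D+z),\qquad
B_\alpha(D)=\int_M\frac{G(D,\xi)\,\alpha}{D+z-\xi},
\]
and put $B=B_1$. Then $\Pi(D+z)B_\alpha(D)$ is a polynomial in $D,\lambda,z$.

For $0\le i\le N$, the quotient of $G(D,\xi)\xi^i-g(D)(D+z)^i$ by $D+z-\xi$ is a polynomial in $\xi$ of degree at most $2N-1<n$. Its integral is zero, and therefore
\begin{equation}\label{e31}
B(D)=g(D)\,I(D+z),\qquad B_{\xi^i}(D)=(D+z)^iB(D)\quad(0\le i\le N).
\end{equation}
The expansion of $I$ at $D=\infty$ begins with $(\int_Mx^n)D^{-n-1}$. Together with Lemma \ref{l32}, this shows that $B\ne0$.

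\begin{lemma}\label{l33}
The $\C[\lambda,z]$-linear maps $\psi:\cQ\to\F$ satisfying $\psi(\nabla v)=D\psi(v)$ form a one-dimensional vector space over $\F$. It is spanned by a map $\varphi$ such that $\varphi(1)=1$ and, for $j\ge1$ and $\alpha\in\cE[z]$,
\begin{equation}\label{e32}
\varphi(q^{-j}\alpha)=B_\alpha\bigl(D+(j-1)z\bigr)\prod_{i=0}^{j-2}B(D+iz).
\end{equation}
\end{lemma}

\begin{proof}
Extend $\psi$ linearly over $\F$. The condition $\psi\nabla=D\psi$ says that for all $j\in\Z$ and all $\alpha$,
\begin{equation}\label{e33}
\psi\bigl(q^{j-1}(D-jz+z-\xi)\alpha\bigr)=\psi(q^jA\alpha).
\end{equation}
By Lemma \ref{l31}, $q^j\xi^i=(\nabla-jz)^iq^j$ for $i\le N$. Hence $\psi(q^j\xi^i)=(D-jz)^i\psi(q^j)$, which gives
\begin{equation}\label{e34}
\psi(q^jA\alpha)=\psi(q^j)\int_MG(D-jz,\xi)\,\alpha .
\end{equation}
Replacing $\alpha$ by $(D-jz+z-\xi)^{-1}\alpha$ in \eqref{e33} and \eqref{e34}, we obtain
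\begin{equation}\label{e35}
\psi(q^{j-1}\alpha)=B_\alpha(D-jz)\,\psi(q^j).
\end{equation}
Since $B\neq0$, the case $\alpha=1$ determines every $\psi(q^j)$ from $\psi(1)$, and then \eqref{e35} determines $\psi$.

Conversely, choose $\psi(1)$ and define $\psi$ by \eqref{e35}. By \eqref{e31} we have $\psi(q^j\xi^i)=(D-jz)^i\psi(q^j)$ for $i\le N$. So \eqref{e34} holds, and together with \eqref{e35} it implies \eqref{e33}. Formula \eqref{e32} follows by iterating \eqref{e35}.
\end{proof}

The shift operators are now described by the rational functions
\[
R_p=\varphi(S_p1),\qquad p\in k\Z .
\]

\begin{lemma}\label{l34}
For every $p\in k\Z$ the following hold.
\begin{enumerate}
\item $R_p\cdot(R_{-p})^{(p)}=1$.
\item $B(D)\,R_p(D+z)=R_p(D)\,B^{(p)}(D)$.
\item The denominator of $R_p$ is a product of forms $D-a\lambda+jz$ with $a\in\cA$ and integers $j\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
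The maps $v\mapsto\varphi(S_pv)^{(-p)}$ and $v\mapsto\varphi(q^{-1}v)(D-z)$ both satisfy the conditions of Lemma \ref{l33}. Hence they are multiples of $\varphi$, and evaluation at $v=1$ gives
\[
\varphi(S_pv)=R_p\,\varphi(v)^{(p)},\qquad \varphi(q^{-1}v)(D)=B(D)\,\varphi(v)(D+z).
\]
Taking $v=S_{-p}1$ in the first formula proves (1). Applying $\varphi$ to $q^{-1}S_p1=S_p(q^{-1})$ proves (2). Since $S_p1$ has degree zero, it is a finite sum
\begin{equation}\label{e36}
S_p1=\sum_{j\ge0}q^{-j}\alpha_j,\qquad \alpha_j\in\cE[z],\quad\alpha_0\in\C .
\end{equation}
So (3) follows from \eqref{e32}.
\end{proof}

\section{Possible difference equations}\label{s4}

Lemma \ref{l34} leaves very little freedom for $B$. We also use the symmetry of $G$, in the following form:
\begin{equation}\label{e41}
g\text{ is invariant under the substitution }(D,z)\mapsto(D+z,-z).
\end{equation}
This substitution takes $D-a\lambda+\gamma z$ to $D-a\lambda+(1-\gamma)z$.

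\begin{lemma}\label{l41}
\begin{enumerate}
\item The polynomial $g$ does not depend on $\lambda$.
\item There are integers $m_a$, with $m_a\ge0$ for $a\neq0$, such that
\[
I(D)=\Bigl(\int_Mx^n\Bigr)\prod_{a\in\cA\cup\{0\}}(D-a\lambda)^{-m_a}.
\]
The exponents $m_\pm=m_{a_\pm}$ are positive.
\item For $p>0$, the function $R_p$ is a non-zero constant times
\[
\prod_{a>0}\ \prod_{j=1-pa}^{0}(D-a\lambda+jz)^{m_a}\cdot\prod_{a<0}\ \prod_{j=1}^{-pa}(D-a\lambda+jz)^{-m_a}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Call the linear forms $D-a\lambda+jz$, with $a\in\cA$ and $j\in\Z$, \textbf{special}. They are permuted by $D\mapsto D+z$, and also by $\lambda\mapsto\lambda+pz$ because $pa\in\Z$. By Lemma \ref{l34} (1) and (3), each $R_p$ is a non-zero constant times a product of integral powers of special forms.

The function $I$ is homogeneous in $D$ and $\lambda$, its denominator divides $\Pi(D)$, and its leading term at $D=\infty$ is $(\int_Mx^n)D^{-n-1}$. So it equals $\int_Mx^n$ times a finite product $\prod_{a\in\C}(D-a\lambda)^{-m_a}$, in which $m_a\le0$ for $a\notin\cA$. Let $F$ be the only component of level $a_\pm$. The localization formula shows that $m_\pm=\dim_\C F+1$, since the top power of $x$ has non-zero integral over $F$.

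Consider the irreducible factors of $B=g(D)I(D+z)$ that are not special. By Lemma \ref{l34} (2), this finite set is permuted, up to scalars, by $\lambda\mapsto\lambda+pz$. Each of its members is therefore fixed by a non-zero shift of $\lambda$, and so does not depend on $\lambda$. Hence $m_a=0$ for $a\notin\cA\cup\{0\}$, and every irreducible factor of $g$ that involves $\lambda$ is special.

Now fix $a\in\cA$. Let $o_j$ and $r_j$ be the exponents of $D-a\lambda+jz$ in $B$ and in $R_p$, and put $O(j)=\sum_{i\le j}o_i$. Lemma \ref{l34} (2) reads $o_j+r_{j-1}=r_j+o_{j+pa}$. As only finitely many of these numbers are non-zero,
\begin{equation}\label{e42}
r_j=O(j)-O(j+pa).
\end{equation}
If $a=0$, all $r_j$ vanish.

Let $a\neq0$. Given $i$, choose $p\in k\Z$ so that $j=i-pa$ is negative and $O(j)=0$. Then $r_j\ge0$ by Lemma \ref{l34} (3), so $O(i)\le0$. On the other hand, $I(D+z)$ contributes only to $o_1$. Thus for $j\le0$ the number $o_j$ is the multiplicity of a factor of $g$, and is non-negative. It follows that $g$ has no factor $D-a\lambda+jz$ with $j\le0$. By \eqref{e41} it has none with $j\ge1$ either. This proves (1).

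Consequently $O(j)=0$ for $j\le0$ and $O(j)=-m_a$ for $j\ge1$. The inequality $O(1)\le0$ completes the proof of (2), and \eqref{e42} gives (3).
\end{proof}

\section{Proof of the main theorem}\label{s5}

We now compare the formula for $R_p$ with the fact that the classes $\alpha_j$ in \eqref{e36} are polynomial in $\lambda$ and $z$. Reversing the action changes the signs of the levels. We may therefore assume that
\begin{equation}\label{e51}
-a_-\ge a_+,\qquad\text{and that } m_-\ge m_+\ \text{ if }\ -a_-=a_+ .
\end{equation}
For $a\in\cA\cup\{0\}$ put $d_a=a-a_-$, and let $h=a_+-a_-$. Then $0\le d_a\le h$ and $h/2\le d_0<h$. Fix
\[
p=2k,\qquad J=pd_0,
\]
so that $J$ is an integer and $J\ge2$.

\begin{lemma}\label{l51}
In \eqref{e36} we have $\alpha_j=0$ for $j>J$, and $(\xi-a_-\lambda)^{n+1}\alpha_J=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{l31}, every element of the image of $A$ is obtained by applying a polynomial in $\nabla$ to $1$. Induction on the degree then shows that for each $f\in\C[\lambda,z][D]$ there is $f_1\in\C[\lambda,z][D]$ with $f(\nabla)1=f(\xi)+qf_1(\nabla)1$. For $f=\Pi$ this says $\Pi(\nabla)1=qf_1(\nabla)1$. Applying $S_p$, we get
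\[
\Pi^{(p)}(\nabla)\,S_p1=q\,f_1^{(p)}(\nabla)\,S_p1 .
\]
Let $j$ be the largest index with $\alpha_j\ne0$. The operator $\nabla$ does not lower powers of $q$, so the coefficient of $q^{-j}$ gives
\[
\prod_{a\in\cA}\bigl(\xi-a\lambda-(j+pa)z\bigr)^{n+1}\alpha_j=0 .
\]
Hence $\alpha_j$ vanishes on every fixed component whose level is not $-j/p$. It follows that $j\le J$. If $j=J$, then $\alpha_J$ is supported at level $a_-$, and otherwise $\alpha_J=0$. In both cases the last assertion holds.
\end{proof}

Introduce a variable $s$ by $D=a_-\lambda-Jz+s$, and define
\[
\theta(s)=R_p(D)\Big/\prod_{i=0}^{J-1}B(D+iz).
\]
By Lemma \ref{l41} (1), the polynomial $g$ is a non-zero constant times $z^{N-N'}\prod_{l=1}^{N'}(D+\gamma_lz)$, for some $N'\le N$ and $\gamma_l\in\C$. By \eqref{e31} and Lemma \ref{l41} (2) and (3), the function $R_p$ and the factors $I$ together contribute $(D-a\lambda+jz)^{m_a}$ to $\theta$ for $1-pa\le j\le J$. Writing $i=J-j$, we find
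\begin{equation}\label{e52}
\theta(s)=\frac{\kappa}{z^{(N-N')J}}\cdot
\frac{\displaystyle\prod_{a\in\cA\cup\{0\}}\ \prod_{i=0}^{pd_a-1}(d_a\lambda+iz-s)^{m_a}}
{\displaystyle\prod_{l=1}^{N'}\ \prod_{i=1}^{J}\bigl(d_0\lambda+(i-\gamma_l)z-s\bigr)}
\end{equation}
with $\kappa\in\C^*$. The product for $a=a_-$ is empty, so $\theta$ is a power series in $s$ over $\C(\lambda,z)$.

\begin{lemma}\label{l52}
The coefficients of $1,s,\dots,s^{m_--1}$ in $\theta(s)$ lie in $\C[\lambda^{\pm1},z]$.
\end{lemma}

\begin{proof}
We regard all functions as rational functions of $s$ over $\C(\lambda,z)$. A form $D-a\lambda+jz$ vanishes at $s=0$ only if $a=a_-$ and $j=J$. By \eqref{e32}, the functions $\varphi(q^{-j}\alpha_j)$ with $j<J$ are therefore regular at $s=0$. By Lemma \ref{l41}, the function
\[
C=g\bigl(D+(J-1)z\bigr)\prod_{i=0}^{J-2}B(D+iz)
\]
is regular and non-zero there, and so is each of its factors. Put
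\[
K(s)=\int_M\frac{\alpha_J}{a_-\lambda+s-\xi}=\sum_{i=0}^ns^{-i-1}\int_M(\xi-a_-\lambda)^i\alpha_J ,
\]
where the second equality comes from Lemma \ref{l51}. The coefficients of $K$ lie in $\C[\lambda,z]$.

For $D'=D+(J-1)z$ we have $D'+z=a_-\lambda+s$, so $B_{\alpha_J}(D')-g(D')K(s)$ is a polynomial. By \eqref{e32}, \eqref{e36} and Lemma \ref{l51}, it follows that $R_p/C-K$ is regular at $s=0$. But $R_p/C=\theta(s)\,I(a_-\lambda+s)$, and by Lemma \ref{l41} (2),
\[
1/I(a_-\lambda+s)\in s^{m_-}\,\C[\lambda^{\pm1}][[s]].
\]
Hence $\theta(s)\equiv K(s)/I(a_-\lambda+s)$ modulo $s^{m_-}$, which proves the lemma.
\end{proof}

The constant coefficient already determines $g$.

\begin{lemma}\label{l53}
We have $N'=N$. If $N\ge1$, then $d_0=h/2$ and $\gamma_l=1/2$ for all $l$.
\end{lemma}

\begin{proof}
Since $m_-\ge1$, Lemma \ref{l52} gives $\theta(0)\in\C[\lambda^{\pm1},z]$. At $s=0$ every linear form in the two products of \eqref{e52} involves $\lambda$. The power of $z$ in front cannot cancel, and so $N'=N$.

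Put $z=1$ and $s=0$. The linear forms in the upper product vanish at the points $\lambda=-i/d_a$, where $0\le i<pd_a$ and $0<d_a\le h$. All these points lie in
\[
\Lambda=(-p,-1/h]\cup\{0\}.
\]
As $\theta(0)$ has no pole at any $\lambda\neq0$, the zeros $(\gamma_l-i)/d_0$, $1\le i\le J$, of the lower product also lie in $\Lambda$. The cases $i=1$ and $i=J$ show that $\gamma_l$ is real and $0<\gamma_l\le1$.

By \eqref{e41}, the multiset of the $\gamma_l$ is invariant under $\gamma\mapsto1-\gamma$. Thus $0<\gamma_l<1$. Now the case $i=1$ gives $(\gamma_l-1)/d_0\le-1/h$, that is, $1-\gamma_l\ge d_0/h$. By symmetry $\gamma_l\ge d_0/h$ as well. Since $d_0/h\ge1/2$, both inequalities are equalities, with $d_0/h=1/2$.
\end{proof}

At this point the difference equation is that of an intersection of $N$ quadrics. The higher coefficients of $\theta$ rule out $N\ge2$.

\begin{proof}[\textbf{Proof of Theorem \ref{t11}}]
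By Lemma \ref{l32}, $N\ge0$. Suppose that $N\ge2$. By Lemma \ref{l53}, $d_0=h/2$, so \eqref{e51} gives $m_-\ge m_+$. Write $m=m_+\ge1$.

Put $z=1$ and $\epsilon=h\lambda+1$. Consider the linear forms in \eqref{e52} at the point $s=\epsilon=0$. In the upper product their values are $i-d_a/h$ with $d_a>0$, which vanish only for $a=a_+$ and $i=1$. In the lower product their values are $i-1$, which vanish only for $i=1$. Hence
\[
\theta(s)=U\cdot\frac{(\epsilon-s)^m}{(\epsilon-2s)^N},
\]
where $U$ is a unit of $\C[[s,\epsilon]]$. By Lemma \ref{l52}, the coefficients of $1,s,\dots,s^{m-1}$ in $\theta$ have no pole at $\epsilon=0$. The same is then true for $\theta/U$.

The coefficient of $s^{m-1}$ in $\theta/U$ is $\pm c\,\epsilon^{1-N}$, where
\[
c=\operatorname*{Res}_{y=0}\frac{(1+y)^m}{y^m(1+2y)^N}\,dy
=\operatorname*{Res}_{t=0}\frac{(1-t)^{N-2}}{t^m(1+t)^N}\,dt
\]
by the substitution $y=t/(1-t)$. Up to sign, $c$ is the coefficient of $t^{m-1}$ in $(1+t)^{N-2}(1-t)^{-N}$, which is positive because $N\ge2$. So this coefficient of $\theta/U$ has a pole of order $N-1\ge1$ at $\epsilon=0$, a contradiction. Therefore $N=0$ or $N=1$.
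\end{proof}

\section{Actions with $n+1$ fixed points}\label{s6}

In this section we show that small degree forces large index. We begin with an elementary inequality. Define
\[
f(t)=\begin{cases}t,&t\le0,\\ \frac13(1+\log3t),&t>0,\end{cases}
\qquad
\Phi(a)=2\int_0^{1/2}f(a-y)\,dy .
\]

\begin{lemma}\label{l61}
For $0\le a\le1$ we have $\Phi(a)+\Phi(1-a)\ge\frac23\log\frac32$.
\end{lemma}

\begin{proof}
By symmetry and continuity we may take $a=\frac12-v$ with $0<v<\frac12$. A primitive of $f$ is $t^2/2$ for $t\le0$ and $\frac t3\log3t$ for $t>0$. Therefore
\begin{align*}
\tfrac32\bigl(\Phi(a)+\Phi(1-a)\bigr)
&=a\log3a+(1-a)\log\bigl(3(1-a)\bigr)-v\log3v-\tfrac32v^2\\
&=\log\tfrac32+\sum_{l\ge1}\frac{(2v)^{2l}}{2l(2l-1)}-v\log3v-\tfrac32v^2\\
&\ge\log\tfrac32+v\Bigl(\tfrac12v+\tfrac43v^3-\log3v\Bigr).
\end{align*}
The expression in the last bracket has derivative $\frac12+4v^2-\frac1v<0$ on $(0,\frac12]$. Its value at $v=\frac12$ is $\frac5{12}-\log\frac32>0$. So it is positive.
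\end{proof}

\begin{lemma}\label{l62}
In the situation of Theorem \ref{t12}, let $V=\int_Mx^n$. Then
\[
k\ge\tfrac43\bigl((n+1)\log\tfrac32-\log V\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $k\le n+1-\log V$, since otherwise the inequality is immediate. Let $W_i^+$ be the multiset of positive weights at $P_i$, and let $W_i^-$ be the multiset of absolute values of the negative weights.

Every positive integer is the sum of the values of Euler's totient function at its divisors. Summing Lemma \ref{l23} (2) over $m$ with these values as coefficients, we get
\begin{equation}\label{e61}
\sum_{w\in W_i^-}w\le\sum_{j<i}(a_i-a_j).
\end{equation}
The localization formula for $\prod_{j\ne i}(\xi-a_j\lambda)$ shows that $\prod_{j\ne i}|a_i-a_j|$ is $V$ times the absolute value of the product of the weights at $P_i$. By Lemma \ref{l23} (3), it follows that
\begin{equation}\label{e62}
\prod_{w\in W_i^+}w\ge\frac1V\prod_{j>i}(a_j-a_i).
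\end{equation}

Divide all weights and levels by $a_n-a_0$, and translate the levels so that $a_0=0$ and $a_n=1$. This preserves \eqref{e61} and \eqref{e62}, because $W_i^+$ has $n-i$ elements. By \eqref{e21}, the sum of the weights at $P_i$ is $\ell(a_i)$, for an affine function $\ell$ of slope $-k$.

Let $a_i\le y<a_{i+1}$. Put $r=n-i$ and $\rho=V^{-1/r}$, and let $\mu$ be the geometric mean of the $r$ numbers $a_j-y$ with $j>i$. The geometric mean is superadditive, so that of the numbers $a_j-a_i$ is at least $\mu+y-a_i$. Also $r\rho\ge r-\log V$. By \eqref{e62} and the inequality of arithmetic and geometric means,
\[
\sum_{w\in W_i^+}w\ge r\rho\mu+(r-\log V)(y-a_i).
\]
By \eqref{e61},
\[
-\sum_{w\in W_i^-}w\ge\sum_{j\le i}(a_j-y)+(i+1)(y-a_i).
\]
We add these inequalities and subtract $k(y-a_i)$. Since $k\le n+1-\log V$, and since $t\ge\frac13(1+\log3t)$ for $t=\rho\mu$, the result is
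\[
\ell(y)\ge r\rho\mu+\sum_{j\le i}(a_j-y)\ge\sum_{j=0}^nf(a_j-y)-\tfrac13\log V .
\]
This holds for all $y\in[0,1)$. Averaging over $0\le y\le\frac12$, and doing the same for the reversed action, we obtain
\[
\ell(\tfrac14)\ge\sum_j\Phi(a_j)-\tfrac13\log V,\qquad
-\ell(\tfrac34)\ge\sum_j\Phi(1-a_j)-\tfrac13\log V .
\]
The left sides add up to $k/2$, so the lemma follows from Lemma \ref{l61}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t12}}]
All even Betti numbers of $M$ equal 1. If $k>(n+1)/2$, then $k$ is $n+1$ or $n$ by Theorem \ref{t11}, and Theorem \ref{t24} gives Case (1) or Case (2). If $k\le(n+1)/2$, then Lemma \ref{l62} gives
\[
\log V\ge(n+1)\bigl(\log\tfrac32-\tfrac38\bigr)>0.03\,(n+1)>(n+1)\log1.03 .
\]
This is Case (3).
\end{proof}

\section{Comparison with projective and oriented manifolds}\label{s7}

For projective manifolds of small codimension, the hypothesis on the Betti numbers is automatic. By the Barth--Larsen theorem \cite{La}, if $X\subset\CP^{n+e}$ is smooth of dimension $n$, then the restriction $H^i(\CP^{n+e};\Z)\to H^i(X;\Z)$ is an isomorphism for $i\le n-e$. The conclusion also becomes stronger. By the theorem of Kobayashi and Ochiai \cite{KO}, if $L$ is ample and $c_1(X)=k\,c_1(L)$ with $k=n+1$ or $k=n$, then $(X,L)$ is $(\CP^n,\mathcal{O}(1))$ or $(Q_n,\mathcal{O}(1))$, respectively.

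\begin{proof}[\textbf{Proof of Theorem \ref{t13}}]
The linear span of $X$ is invariant, so we may assume that $X$ spans $\CP^{n+e}$ and that $e\ge1$. The circle acts on $X$ in a Hamiltonian way for an invariant Fubini--Study form. Since $n-e\ge2$, the hyperplane class $x$ generates $H^2(X;\Z)$, and $c_1(X)=kx$ for an integer $k$.

Normalize the weights of the action on $\C^{n+e+1}$ to be $0=u_0\le\dots\le u_{n+e}=h$, where $h>0$. A general point of $X$ has no zero coordinate. The two limits of its $\C^*$-orbit are fixed points $P_-$ and $P_+$ of $X$ that lie in the eigenspaces of weight $0$ and $h$.

The weights of $X$ at $P_-$, zeros included, are obtained from $u_1,\dots,u_{n+e}$ by deleting $e$ of them. So their sum is at least $\sum_{j=0}^{n+e}u_j-eh$. Likewise, minus the sum of the weights at $P_+$ is at least $\sum_{j=0}^{n+e}(h-u_j)-eh$. The sums of the weights at $P_-$ and $P_+$ differ by $kh$, and therefore $k\ge n+1-e$.

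It follows that $k>(n+1)/2$ and $2(n+1-k)\le2e\le n-e$. By the Barth--Larsen theorem, the hypotheses of Theorem \ref{t11} hold. Hence $k=n+1$ or $k=n$, and by the Kobayashi--Ochiai theorem $X$ has degree 1 or 2.
\end{proof}

The two varieties of Example \ref{e26} embed with $n=2e$ and have $\C^*$-actions. Our method does not reach the remaining range $2e<n<3e$ of Hartshorne's conjecture.

For oriented manifolds the picture is different. In the classification of \cite{J}, a linear action on $\CP^3$ gives one of the two types. The actions on $Q_3$, $V_5$ and $V_{22}$ fall into the other type, that of two 6-spheres, and so does Petrie's exotic action on $\CP^3$ \cite{P}. Petrie's manifold has degree 1 and weights that are not linear, so the statement on weights in Theorem \ref{t12} fails for smooth actions. The proof above depends on the shift operators, which have no known counterpart without a symplectic form. It leaves Petrie's conjecture for smooth actions open.

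\begin{thebibliography}{GMP}

\bibitem[A]{A} M. Atiyah: \emph{Convexity and commuting Hamiltonians.} Bull. London Math. Soc. \textbf{14} (1982), 1--15.

\bibitem[AB]{AB} M. Atiyah and R. Bott: \emph{The moment map and equivariant cohomology.} Topology \textbf{23} (1984), 1--28.

\bibitem[B]{B} A. Beauville: \emph{Quantum cohomology of complete intersections.} Mat. Fiz. Anal. Geom. \textbf{2} (1995), 384--398.

\bibitem[G]{G} A. Givental: \emph{Equivariant Gromov--Witten invariants.} Internat. Math. Res. Notices (1996), 613--663.

\bibitem[GS]{GS} L. Godinho and S. Sabatini: \emph{New tools for classifying Hamiltonian circle actions with isolated fixed points.} Found. Comput. Math. \textbf{14} (2014), 791--860.

\bibitem[GMP]{GMP} E. Gonz\'alez, C. Y. Mak, and D. Pomerleano: \emph{Affine nil-Hecke algebras and quantum cohomology.} Adv. Math. \textbf{415} (2023); arXiv:2202.05785.

\bibitem[Har]{Har} R. Hartshorne: \emph{Varieties of small codimension in projective space.} Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

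\bibitem[Hat]{Hat} A. Hattori: \emph{$S^1$-actions on unitary manifolds and quasi-ample line bundles.} J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{31} (1985), 433--486.

\bibitem[I1]{I1} H. Iritani: \emph{Shift operators and toric mirror theorem.} Geom. Topol. \textbf{21} (2017), 315--343.

\bibitem[I2]{I2} H. Iritani: \emph{Fourier analysis of equivariant quantum cohomology.} arXiv:2501.18849.

\bibitem[J]{J} D. Jang: \emph{Circle actions on 6-dimensional oriented manifolds with 4 fixed points.} arXiv:2204.10998.

\bibitem[JT]{JT} D. Jang and S. Tolman: \emph{Hamiltonian circle actions on eight dimensional manifolds with minimal fixed sets.} Transform. Groups \textbf{22} (2017), 353--359.

\bibitem[K]{K} F. Kirwan: \emph{Cohomology of quotients in symplectic and algebraic geometry.} Princeton University Press, 1984.

\bibitem[KO]{KO} S. Kobayashi and T. Ochiai: \emph{Characterizations of complex projective spaces and hyperquadrics.} J. Math. Kyoto Univ. \textbf{13} (1973), 31--47.

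\bibitem[La]{La} M. E. Larsen: \emph{On the topology of complex projective manifolds.} Invent. Math. \textbf{19} (1973), 251--260.

\bibitem[Li1]{Li1} H. Li: \emph{Hamiltonian circle actions with minimal isolated fixed points.} arXiv:1407.1948.

\bibitem[Li2]{Li2} H. Li: \emph{Hamiltonian $S^1$-manifolds which are like a coadjoint orbit of $G_2$.} arXiv:2403.01825.

\bibitem[LT]{LT} H. Li and S. Tolman: \emph{Hamiltonian circle actions with minimal fixed sets.} arXiv:0905.4049.

\bibitem[LJ]{LJ} T. Liebenschutz-Jones: \emph{Shift operators and connections on equivariant symplectic cohomology.} arXiv:2104.01891.

\bibitem[M]{M} D. McDuff: \emph{Some 6-dimensional Hamiltonian $S^1$-manifolds.} J. Topol. \textbf{2} (2009), 589--623.

\bibitem[OP]{OP} A. Okounkov and R. Pandharipande: \emph{The quantum differential equation of the Hilbert scheme of points in the plane.} Transform. Groups \textbf{15} (2010), 965--982.

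\bibitem[P]{P} T. Petrie: \emph{Smooth $S^1$ actions on homotopy complex projective spaces and related topics.} Bull. Amer. Math. Soc. \textbf{78} (1972), 105--153.

\bibitem[S]{S} P. Seidel: \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings.} Geom. Funct. Anal. \textbf{7} (1997), 1046--1095.

\bibitem[T]{T} S. Tolman: \emph{On a symplectic generalization of Petrie's conjecture.} Trans. Amer. Math. Soc. \textbf{362} (2010), 3963--3996.

\end{thebibliography}

\end{document}
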